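\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\A{\mathbb A}
\def\bG{\mathbf G}\def\bL{\mathbf L}\def\bT{\mathbf T}\def\bN{\mathbf N}
\def\bX{\mathbf X}\def\bY{\mathbf Y}\def\bZ{\mathbf Z}
\def\fg{\mathfrak g}\def\fn{\mathfrak n}\def\fb{\mathfrak b}\def\ft{\mathfrak t}
\def\fq{\mathfrak q}\def\fu{\mathfrak u}\def\fv{\mathfrak v}\def\fa{\mathfrak a}
\def\fm{\mathfrak m}\def\fZ{\mathfrak Z}
\def\cS{\mathcal S}\def\cK{\mathcal K}\def\cQ{\mathcal Q}\def\cD{\mathcal D}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\cR{\mathcal R}\def\cI{\mathcal I}\def\cC{\mathcal C}
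\def\Ad{\operatorname{Ad}}\def\sgn{\operatorname{sgn}}\def\rad{\operatorname{rad}}
\def\dist{\operatorname{dist}}\def\diag{\operatorname{diag}}\def\Wh{\operatorname{Wh}}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}
\def\inp#1#2{\langle #1,#2\rangle}

\title{Smooth transfer of Kloosterman integrals\\ for real reductive symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

Harish-Chandra's analysis on a real reductive group has a spectral side, which ends in the Plancherel theorem, and a geometric side, the theory of orbital integrals. For Whittaker functions the spectral side is now in place. The Plancherel theorem announced by Harish-Chandra in 1982 is proved by Wallach in \cite{Wal24}, and the uniformly tempered estimates for the Whittaker integral were established by van den Ban \cite{vdB23}. On the geometric side the orbital integrals are replaced by the Kloosterman integrals, which make up the Kuznetsov formula and its relative versions for symmetric spaces. For these one would like to have counterparts of Bouaziz's description of the space of orbital integrals \cite{Bou94} and of Shelstad's transfer theorem \cite{She79}.

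The transfer problem goes back to Jacquet and Ye. In order to characterize quadratic base change, they compared the Kuznetsov formula for $\GL_n$ with the relative formula for Hermitian matrices. For this comparison smooth transfer was proved by Jacquet \cite{Jac03} over $p$-adic fields and by Aizenbud and Gourevitch \cite{AG13} over $\R$. Both proofs use partial Fourier transforms on spaces of matrices, a tool particular to $\GL_n$. Jacquet \cite{Jac91} and Mao \cite{Mao98} proposed a similar comparison between symmetric matrices and the metaplectic cover of $\GL_n$; for its fundamental lemma see \cite{Do15}. In rank one such comparisons and the resulting Bessel identities are well understood, see for instance \cite{BM05}. As far as we know, archimedean transfer in general rank has not been available for the Jacquet--Mao comparison, nor for groups other than $\GL_n$.

In this paper we prove smooth transfer, in arbitrary rank, for a class of symmetric spaces that contains these cases. Let $\bG$ be a quasi-split reductive group over $\R$ with simply connected derived group, and let $\tau$ be a pinned automorphism with $\tau^2=1$. Let $X$ be a symmetric space of elements satisfying $x=\tau(x)^t$, and let $X'$ be the corresponding coset in a suitable double cover of $\bG^\tau(\R)$. Write $\cK(X)$ and $\cK(X')$ for their spaces of Kloosterman integrals of Schwartz functions. Our main result, Theorem \ref{t:main}, is the equality
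$$
\cK(X)=\gamma\,\cK(X')
$$
with an explicit locally constant transfer factor $\gamma$. It contains the Jacquet--Ye transfer for every quasi-split real group with simply connected derived group. It also contains the Jacquet--Mao transfer at real and complex places, together with its analogue for all split simply laced groups. A third special case compares the real forms of $\SL_{2n}/\mathrm S(\GL_n\times\GL_n)$ with the metaplectic group. The Bessel identities for all infinitesimal characters follow, see Corollary \ref{c:bessel}. We do not treat the case in which $\tau$ interchanges two adjacent simple roots. Moreover, the required cover does not always exist; for instance it does not for $\tau=1$ and $\bG$ split of type $C_2$.

The proof rests on two structure theorems, which together show that $\cK(X)$ is determined by the Toda system and by rank one data. We describe them along with the contents of the paper.

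Section \ref{s:statement} contains the precise statement. In Section \ref{s:spaces} we introduce a class of spaces containing both $X$ and $X'$. Each has a map $\Delta$ to a real vector space, given by generalized principal minors. Away from $\Delta=0$ the Kloosterman integrals are those of Levi subgroups, so the problem is to understand their germs at $\Delta=0$.

In Section \ref{s:moderate} we show that Kloosterman integrals make sense for functions of uniformly moderate growth, and that locally they agree with Kloosterman integrals of Schwartz functions. The scaling argument is an archimedean version of the use of small compact subgroups in \cite{MW87}, and is close in spirit to \cite{NV21}. The corresponding $p$-adic statement on Bessel functions is due to Baruch and to Lapid and Mao, see \cite{LM13}. Section \ref{s:singular} concerns equivariant distributions with singular support. It uses the transversality argument of Shalika \cite{Sha74}, as developed in \cite{AG15}, and a filtration argument of Kostant \cite{Kos78}. In Section \ref{s:bessel} we show that every Bessel function is the Kloosterman integral of a function of moderate growth. Here we depend on Harish-Chandra's uniqueness theorem for Whittaker vectors and on the exactness theorem of Casselman, Hecht and Mili\v ci\'c.

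The first structure theorem is the germ expansion, Theorem \ref{t:germ}. Modulo contributions of proper Levi subgroups, every Kloosterman integral is a combination of finitely many fixed Bessel functions, with coefficients that are smooth functions of $\Delta$. This is an archimedean counterpart of the germ expansion of Jacquet and Ye \cite{JY99}, and it resembles Malgrange's preparation theorem. The finiteness result behind it is proved in the appendix.

The second structure theorem, Theorem \ref{t:hartogs}, is of Hartogs type. In rank at least two, a solution of the Toda system which is a Kloosterman integral away from $\Delta=0$ is a Bessel function. The two theorems reduce the transfer to rank one. That case is a stationary phase computation, given in Section \ref{s:rankone}, and the proof is completed in Section \ref{s:proof}.

\section{Kloosterman integrals and transfer factors}\label{s:statement}

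Boldface letters denote algebraic groups and varieties over $\R$. We write $\cS(M)$ for the Schwartz space of a Nash manifold $M$, see \cite{AG08}. If $U\subset M$ is open and semi-algebraic, then $\cS(U)$ is the closed subspace of functions that are flat on $M\setminus U$. For two such sets, $\cS(U_1\cup U_2)=\cS(U_1)+\cS(U_2)$.

Let $\bG$ be a connected quasi-split reductive group whose derived group $\bL$ is simply connected. We fix a pinning which is stable under complex conjugation. It consists of a maximal torus $\bT$, a maximal unipotent subgroup $\bN$, and root vectors $E_\alpha\in\fn_\C$ for $\alpha$ in the set $\Pi$ of simple roots. Let $g\mapsto g^t$ be the anti-involution which is the identity on $\bT$ and for which $[E_\alpha,E_\alpha^t]=\alpha^\vee$. Let $\lambda:\bN\to\mathbb G_a$ be the homomorphism with $d\lambda(E_\alpha)=1$ for all $\alpha\in\Pi$. For $\GL_n$ we take $\bN$ lower triangular, and $g^t$ is the transpose.

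Let $\tau$ be an automorphism of $\bG$ over $\R$ which preserves the pinning and satisfies $\tau^2=1$. We assume that $\bG'=\bG^\tau$ is connected and that no $\alpha\in\Pi$ is adjacent to $\tau\alpha$. By \cite{Ste68}, the group $\bG'$ is quasi-split, with maximal torus $\bT^\tau$, maximal unipotent subgroup $\bN'=\bN^\tau$, and simply connected derived group $\bL'=\bL^\tau$. Its simple roots are the restrictions of the $\alpha\in\Pi/\tau$. The corresponding root vector $E'_\alpha$ is the sum of the $E_\beta$ over the $\tau$-orbit of $\alpha$.

Put $g^*=\tau(g)^t$ and $g\cdot x=gxg^*$. We fix $y_0\in\bT^\tau(\R)$ and define
$$
\bX=\bL\cdot y_0,\qquad \bX'=y_0\bL',\qquad \bY=y_0(\bT\cap\bL').
$$
Thus $\bX$ is a symmetric variety, and $\bY$ is contained in both $\bX$ and $\bX'$.

Let $\Pi_\R\subset\Pi/\tau$ be the set of orbits that are stable under complex conjugation. They are of three types, to which we attach constants $\epsilon_\alpha$:
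\begin{enumerate}
\item[(a)] $\tau\alpha=\alpha=\bar\alpha$, with $\epsilon_\alpha=i$;
\item[(b)] $\tau\alpha\ne\alpha=\bar\alpha$, with $\epsilon_\alpha=1$;
\item[(c)] $\tau\alpha=\bar\alpha\ne\alpha$, with $\epsilon_\alpha=-1$.
\end{enumerate}
Each $\alpha\in\Pi_\R$ determines a subgroup $\SL_2(\R)$ of $\bL'(\R)$.

\begin{defi}
Let $\widetilde G'$ be a central extension of Lie groups of $\bG'(\R)$ by $\{\pm1\}$. For $\alpha\in\Pi_\R$ put $h_\alpha=\exp\pi((E'_\alpha)^t-E'_\alpha)\in\widetilde G'$. The extension is \emph{admissible} if it splits over the identity component of $(\bT\cap\bL')(\R)$ and if $h_\alpha^2=\epsilon_\alpha^2$ for all $\alpha\in\Pi_\R$.
\end{defi}

The second condition says that the cover is non-trivial over the $\SL_2(\R)$ of $\alpha$ exactly in type (a). We fix an admissible cover. Put $X=\bX(\R)$ and $Y=\bY(\R)$. Let $X'$ and $\widetilde Y$ be the preimages of $\bX'(\R)$ and $Y$ in $\widetilde G'$. A function on these is \emph{genuine} if it changes sign under $-1$. Unipotent subgroups lift canonically to the cover. Let $\rho$ and $\rho'$ be the half sums of the positive roots of $\bG$ and $\bG'$. For $F\in\cS(X)$ and genuine $F'\in\cS(X')$ the Kloosterman integrals are
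\begin{align*}
O_F(y)&=|y^{-\rho}|^{1/2}\int_{\bN(\R)}F(nyn^*)\,e^{2i\lambda(n)}\,dn, && y\in Y,\\
O_{F'}(y)&=|y^{-\rho'}|\int_{\bN'(\R)^2}F'(n_1yn_2^t)\,e^{i\lambda(n_1)+i\lambda(n_2)}\,dn_1dn_2, && y\in\widetilde Y.
\end{align*}
The spaces of functions so obtained are denoted by $\cK(X)$ and $\cK(X')$. A \emph{transfer factor} is a locally constant genuine function $\gamma:\widetilde Y\to\C^\times$ such that
\begin{equation}\label{e:gamma}
\gamma(yh_\alpha)=\epsilon_\alpha\gamma(y)\qquad\text{whenever $\alpha\in\Pi_\R$ and $y^\alpha<0$.}
\end{equation}

\begin{lemma}
Transfer factors exist.
\end{lemma}

\begin{proof}
The group $(\bT\cap\bL')(\R)$ is a product of copies of $\R^\times$, indexed by $\Pi_\R$, and of copies of $\C^\times$. Hence the component group of its preimage has order $2^{1+|\Pi_\R|}$ and is generated by $-1$ and the $h_\alpha$. Conjugation by an element $y$ above $\bT^\tau(\R)$ maps $h_\alpha$ to $h_\alpha^{\sgn y^\alpha}$. So $y$ and $h_\alpha$ anticommute if $\alpha$ has type (a) and $y^\alpha<0$, and they commute otherwise.

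A Dynkin diagram is a forest. We may therefore write $\Pi_\R=\Pi_0\sqcup\Pi_1$, with no two adjacent roots in the same part. The group $H_k$ generated by $-1$ and the $h_\alpha$, $\alpha\in\Pi_k$, is abelian. Let $\xi_k$ be its genuine character with $\xi_k(h_\alpha)=\epsilon_\alpha$, except that we put $\xi_0(h_\alpha)=-i\sgn y_0^\alpha$ for $\alpha\in\Pi_0$ of type (a). Choose a lift $\tilde y_0$ of $y_0$. On the component of $y=\tilde y_0h'h''$, with $h'\in H_0$ and $h''\in H_1$, define $\gamma=\xi_0(h')\xi_1(h'')$.

Condition \eqref{e:gamma} is clear unless $\alpha\in\Pi_0$ has type (a). In that case $y^\alpha<0$ means that $(h'')^\alpha=-\sgn y_0^\alpha$. Hence $\gamma(yh_\alpha)/\gamma(y)=(h'')^\alpha\xi_0(h_\alpha)=i$.
\end{proof}

\begin{thm}[Smooth transfer]\label{t:main}
For every transfer factor $\gamma$,
$$
\cK(X)=\gamma\,\cK(X').
$$
\end{thm}

The proof will be completed in Section \ref{s:proof}.

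\begin{rem}\label{r:examples}
The following cases are included.

(1) Let $\bG'$ be any quasi-split group with simply connected derived group. Take $\bG=\mathrm{Res}_{\C/\R}\bG'_\C$, and let $\tau$ be complex conjugation. Then $X=\{x\in y_0\bL'(\C)\mid \bar x^t=x\}$. Only type (c) occurs, so the trivial cover is admissible. For $\gamma$ one may take the product of the signs of the coordinates in the factors $\R^\times$. For $\bG'=\GL_n$ this is the theorem of \cite{AG13}.

(2) Let $\tau=1$, so that $X$ consists of symmetric elements. If $\bG$ is a complex group regarded as a real group, then $\Pi_\R=\emptyset$, and neither a cover nor a transfer factor is needed. If $\bG$ is split and simply laced, the non-linear double cover is admissible. For $\GL_n$ these are the Jacquet--Mao comparisons over $\C$ and $\R$.

(3) Let $\bG$ be split of type $A_{2n-1}$, $D_n$ or $E_6$, and let $\tau$ be non-trivial on $\Pi$. The restriction of the non-linear double cover of $\bG(\R)$ is admissible. Thus real forms of the symmetric varieties with stabilizers $\mathrm S(\GL_n\times\GL_n)$, $\mathrm{Spin}_{n+1}\cdot\mathrm{Spin}_{n-1}$ and $\SL_6\cdot\SL_2$ are compared with double covers of the split groups of types $C_n$, $B_{n-1}$ and $F_4$. For the first of these, compare \cite{MR10}.

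For $\GL_n$ the choice of $y_0$ fixes the determinant. The argument of Lemma \ref{l:centre} gives the version with variable determinant.
\end{rem}

\section{Kloosterman spaces}\label{s:spaces}

We will treat the two sides of Theorem \ref{t:main} simultaneously. By a \emph{Kloosterman space} we mean the following data: a finite covering $X$ of a space $\bX(\R)$ as above, a compatible action of a connected finite covering group $G$ of $\bL(\R)$, and a character $\chi=e^{i\mu}$ of $N=\bN(\R)\subset G$ such that $d\mu(E_\alpha)\neq0$ for all $\alpha\in\Pi$. The space $X$ of Section \ref{s:statement} is an example, with $\mu=2\lambda$. So is $X'$, which arises from $\bG'\times\bG'$ and the interchange of the factors.

Up to the end of Section \ref{s:hartogs}, $X$ is an arbitrary Kloosterman space with $\Pi\ne\emptyset$, and $Y$ denotes the preimage of $\bY(\R)$. We consider all functions on $X$. Every construction commutes with the covering group, so the results also hold for genuine functions on $X'$.

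Let $B=T_0N$ and $\bar B$ be the opposite Borel subgroups of $G$ given by the pinning, with $T_0=B\cap\bar B$, and let $\ft$ be the Lie algebra of $T_0$. We write $\fZ$ for the center of $U(\fg)$ and $\inp\cdot\cdot$ for the Killing form. Let $f\in\bar\fn$ be the element of height $-1$ with $\inp f\xi=d\mu(\xi)$ for $\xi\in\fn$. Let $\rho^\vee\in\ft$ satisfy $\alpha(\rho^\vee)=1$ for all $\alpha\in\Pi$.

The variety $\bX$ is smooth, closed and irreducible, and $X$ is a finite union of symmetric spaces of $G$. The stabilizer $\fg_x$ is the fixed algebra of the involution $\sigma_x\xi=-\Ad(x)\xi^*$. Its orthocomplement $\fq_x$ is the $(-1)$-eigenspace. Every $\bN$-orbit in $\bX$ contains exactly one element normalizing $\bT$, and $B$ has finitely many orbits in $X$; see \cite{Spr85}.

Let $\omega_\alpha$ be the fundamental weights of $\bL$. There are polynomials $\Delta_\alpha$ on $y_0\bL$ with
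$$
\Delta_\alpha(y_0n_1tn_2^t)=t^{-\omega_\alpha}\qquad(n_1,n_2\in\bN,\ t\in\bT\cap\bL).
$$
On $\bX$ we have $\Delta_\alpha=\Delta_{\tau\alpha}$. The $\Delta_\alpha$ with $\alpha\in\Pi/\tau$ are complex linear coordinates of an $N$-invariant map
$$
\Delta:X\to\A,
$$
where $\A$ is a real vector space of dimension $r=|\Pi/\tau|$. The two spaces of Theorem \ref{t:main} give the same map on $\bY$. Put $Z=\Delta^{-1}(0)$, and let $X^\circ$ be the set where no $\Delta_\alpha$ vanishes. Then $X^\circ\simeq N\times Y$. The invariant measure on it is $\delta(y)\,dn\,dy$, where $\delta(y)=|y^{-\rho}|$. We regard functions on $\A$ as functions on $X$ and on $Y$ through $\Delta$.

A point $x\in\bX(\C)$ is called \emph{relevant} if $d\chi$ vanishes on $\fn_\C\cap\fg_{x,\C}$.

\begin{lemma}\label{l:relevant}
{\rm(a)} If $x\in X\setminus X^\circ$, then $d\chi$ does not vanish on $\fn\cap\sigma_x\fn$.

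{\rm(b)} The relevant points of $\bZ=\{\Delta=0\}\subset\bX(\C)$ form finitely many closed $\bN$-orbits. Each of them contains a point $m$ such that $\sigma_m$ preserves $\ft_\C$ and $\fn_\C$ and satisfies $\sigma_mf=-f$.
\end{lemma}

\begin{proof}
We may assume that $x=m$ represents an element $w$ of the Weyl group. Then $\sigma=\sigma_m$ acts on the roots by $-w\tau$, and $\Delta_\alpha(m)\ne0$ if and only if $w\omega_\alpha=\omega_\alpha$. If $w\neq1$, then $\sigma\alpha>0$ for some $\alpha\in\Pi$. This gives (a).

Assume that $m$ is relevant. If $\alpha\in\Pi$ and $\sigma\alpha>0$, then $E_\alpha+\sigma E_\alpha$ lies in $\fn_\C\cap\fg_{m,\C}$. Hence $\sigma\alpha$ is simple and
\begin{equation}\label{e:relevant}
d\chi(\sigma E_\alpha)=-d\chi(E_\alpha).
\end{equation}
The set $J$ of these $\alpha$ is $\sigma$-stable, and $\sigma$ makes all other simple roots negative. Let $w_J$ be the longest element of the Weyl group of $J$. Then $\sigma w_J$ makes all simple roots negative, so $w=w_{\tau J}$. If $m\in\bZ$, it follows that $J=\Pi$. The equations \eqref{e:relevant} then determine $m$ up to the finite center of $\bL$. Finally, orbits of a unipotent group on an affine variety are closed.
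\end{proof}

Let $\cD'_\chi$ be the space of tempered generalized functions $T$ on $X$ with $T(n\cdot x)=\chi(n)T(x)$. It is the dual of the Fr\'echet space
$$
\cQ_\chi=\cS(X)/\overline{\fn_\chi\cS(X)},
$$
where $\fn_\chi$ is the space of operators $\xi+d\chi(\xi)$ with $\xi\in\fn$. The Kloosterman integral
$$
O_F(y)=\delta(y)^{1/2}\int_NF(n\cdot y)\chi(n)\,dn
$$
induces a continuous map $O:\cQ_\chi\to C^\infty(Y)$. We give its image $\cK$ the quotient topology. The map $O$ commutes with multiplication by functions on $\A$.

A subset $\Phi\subset\Pi$ is \emph{stable} if it is invariant under $\tau$ and complex conjugation. Let $\bG_\Phi$ be the corresponding Levi subgroup and $U_\Phi\subset N$ the unipotent radical. Let $X_\Phi$ be the part of $X$ above $\bG_\Phi$. The action identifies $U_\Phi\times X_\Phi$ with the open set
$$
X^\Phi=\{x\in X\mid\Delta_\alpha(x)\neq0\text{ for all }\alpha\notin\Phi\}.
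$$
Integration against $\chi$ over $U_\Phi$ maps $\cS(X^\Phi)$ onto $\cS(X_\Phi)$. Hence $\cK_\Phi:=O(\cS(X^\Phi))$ is the space of Kloosterman integrals of $X_\Phi$, formed with the roots of $\bG_\Phi$. The sets $X^\Phi$ with $\Phi\neq\Pi$ cover $X\setminus Z$. Therefore
\begin{equation}\label{e:flat}
\cK^\flat:=O(\cS(X\setminus Z))=\sum_{\Phi\subsetneq\Pi\ \text{stable}}\cK_\Phi .
\end{equation}

If $T$ is a $\bar\chi$-equivariant generalized function on $X^\circ$, we define $T|_Y$ by
$$
T(n\cdot y)=\bar\chi(n)\,\delta(y)^{-1/2}\,(T|_Y)(y).
$$
For $z\in\fZ$ there is a differential operator $\rad(z)$ on $Y$ with $(zT)|_Y=\rad(z)\,T|_Y$. It also satisfies $O_{zF}=\rad(z)O_F$. The algebra $\cR=\rad(\fZ)$ is the Toda system of $X$.

\begin{lemma}\label{l:toda}
{\rm(a)} The algebra $\cR$ is a polynomial algebra in $r$ generators. The kernel of $\rad$ acts by zero on all generalized functions on $X$.

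{\rm(b)} The two spaces of Theorem \ref{t:main} have the same algebra $\cR$, regarded as an algebra of differential operators on $\bY$.
\end{lemma}

\begin{proof}
For $y\in Y$ we have $\fg=\fn\oplus\ft^\tau\oplus\fg_y$. Modulo $\fg_{y,\C}$, a root vector for a negative root $-\beta$ is congruent to $y^\beta$ times a root vector for $\tau\beta$. It follows from the PBW theorem that $\rad(z)$ is a finite sum $\sum_\nu y^\nu p_\nu(\partial)$, where $\nu$ runs over non-negative integral combinations of simple roots. The constant term $p_0$ is the image of $z$ under the Harish-Chandra homomorphism of the symmetric space. That homomorphism is injective on invariant differential operators. The image of $\fZ$ is the image of the projection $S(\ft)^W\to S(\ft^\tau)^{W^\tau}$, and this projection is onto; see \cite{Hel92}. This proves (a). Since $W^\tau$ is the Weyl group of $\bG'$, the two algebras in (b) have the same constant terms.

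We give $\bX$ and $\bX'$ the metrics induced by the Killing metric of $y_0\bL$. Their Laplacians come from $\fZ$, and the unipotent orbits are orthogonal to $\bY$. On the big cell of $y_0\bL$ consider the function $\Lambda(n_1yn_2^t)=\lambda(n_1)+\lambda(n_2)$. It restricts to the phase of the Kloosterman integral on both spaces. Up to an additive constant, the radial part of either Laplacian is
$$
\partial_\bY^2-|d\Lambda|^2,
$$
where $\partial_\bY^2$ is the flat Laplacian of $\bY$. Now $\Lambda$ is invariant under the isometric involutions $x\mapsto x^*$ and $\tau$. So along $\bY$ its gradient is tangent to both $\bX$ and $\bX'$. Thus $|d\Lambda|^2$ is the same function $\sum_{\alpha\in\Pi} c_\alpha y^\alpha$ for both spaces.

Take two operators, one from each algebra, with the same constant term. Their difference $\sum_{\nu\ne0}y^\nu p_\nu(\partial)$ commutes with the displayed operator. If it were non-zero, a term with $\nu$ minimal would satisfy $(2\partial_\nu+\inp\nu\nu)p_\nu(\partial)=0$. This is impossible.
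\end{proof}

\section{Functions of moderate growth}\label{s:moderate}

Let $\|\cdot\|$ be the Hilbert--Schmidt norm in a faithful unimodular representation of $\bG$, regarded as a function on $X$ and on $G$. For $s\in\R$ and $k\geq0$ put
$$
p_{s,k}(F)=\sum_u\sup_{x\in X}\|x\|^{-s}|uF(x)|,
$$
where $u$ runs over a basis of the elements of order at most $k$ in $U(\fg)$. Let $\cM_s(X)$ be the Fr\'echet space of smooth functions for which $p_{s,k}$ is finite for all $k$, and put $\cM(X)=\bigcup_s\cM_s(X)$. The intersection of the $\cM_s(X)$ is $\cS(X)$.

We fix a dyadic partition of unity in the variable $\|x\|$. It decomposes $F\in\cM_s(X)$ as $\sum_{j}F_j$, where $F_j$ is supported in $2^{j-1}\le\|x\|\le2^{j+1}$ and $p_{s,k}(F_j)\le C_kp_{s,k}(F)$. The series converges in $\cM_{s+1}(X)$.

The following lemma is the place where we use most essentially that $X$ is symmetric.

\begin{lemma}\label{l:proper}
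There exist $c,C>0$ such that for all $x\in X$,
$$
\dist(f,\fq_x)\le c\quad\Longrightarrow\quad\|x\|\le C(1+|\Delta(x)|)^C.
$$
\end{lemma}

\begin{proof}
We may restrict to one orbit $G\cdot x_0$. Put $\sigma=\sigma_{x_0}$. By the Cartan decomposition of a symmetric space, $x=ka\cdot x_0$, where $k$ lies in a maximal compact subgroup. Here $\log a$ lies in one of the finitely many closed chambers of a split abelian subspace $\fa_q\subset\fq_{x_0}$. Let $\beta$ be a simple root of $\fa_q$ for this chamber with $a^\beta$ maximal. Then $\|x\|\le Ca^{C\beta}$, so we may assume that $a^\beta$ is large.

Let $\fu$ be the sum of the positive root spaces whose roots involve $\beta$. For $\xi\in\fu$ the element $\xi+\Ad(a)^2\sigma\xi$ belongs to $\fg_{a\cdot x_0}$, and its second term is $O(a^{-2\beta}|\xi|)$. Hence $f$ is within distance $O(c+a^{-2\beta})$ of $(\Ad(k)\fu)^\perp$.

Suppose for a moment that $f\perp\Ad(k)\fu$. Some $N$-conjugate of $\Ad(k)\fu$ is the sum of the positive eigenspaces of an element $H$ of the split part of $\ft$. The character $d\chi$ vanishes on its intersection with $\fn$. So no simple root is positive on $H$. Therefore $\Ad(k)\fu$ is opposite to the standard nilradical $\fv\subset\fn$ that is conjugate to $\sigma\fu$.

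Put $d=\dim\fu$, and let $v,v_1\in\bigwedge^d\fg$ span $\bigwedge^d\fu$ and $\bigwedge^d\fv$. We have just seen that $f\perp\Ad(k)\fu$ implies $\inp{v_1}{kv}\neq0$. By compactness, $|\inp{v_1}{kv}|$ is bounded away from zero if $c$ is small and $a^\beta$ is large.

The vector $v_1$ lies in the module $U(\fu)\sigma v$ generated by $\sigma v$. Hence
$$
a^{-1}k^{-1}v_1=a^{2\rho_\fu}\Big(\frac{\inp{v_1}{kv}}{\inp{\sigma v}v}\,\sigma v+O(a^{-\beta})\Big),
$$
where $2\rho_\fu$ is the weight of $v$. It follows that
$$
|\inp{\sigma_xv_1}{v_1}|=|\inp{\sigma a^{-1}k^{-1}v_1}{a^{-1}k^{-1}v_1}|\geq c'a^{4\rho_\fu}\geq c'a^\beta .
$$
The function $x\mapsto\inp{\sigma_xv_1}{v_1}$ is an $N$-invariant polynomial. On $Y$ it is a multiple of $y^{-2\rho_\fv}$. As $2\rho_\fv$ is dominant, it is a multiple of a monomial in the $\Delta_\alpha$. The lemma follows.
\end{proof}

\begin{lemma}\label{l:decay}
There exist $\varepsilon>0$ and a neighborhood $\omega$ of $e$ in $G$ with the following property. For all $m$ and $A$ there exist $k$ and $C$ such that
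$$
\Big|\int_G\theta(g)S(g\cdot x)\,dg\Big|\le CR^{-A}\|\theta\|_{C^k}
$$
whenever $R\geq C$, $R/4\le\|x\|\le4R$, $\theta\in C_c^\infty(\omega)$, and $S\in\cD'_\chi$ satisfies $|S|\le p_{-m,m}$ and is supported in $\{|\Delta|\le2R^\varepsilon\}$.
\end{lemma}

\begin{proof}
We may write $S$ as a sum of derivatives of continuous functions of polynomial growth, with bounds depending only on $m$. Hence there is an $m'$ such that
\begin{equation}\label{e:trivial}
\Big|\int_G\Theta(g)S(g_1g\cdot x')\,dg\Big|\le C(\|g_1\|\,\|x'\|)^{m'}\|\Theta\|_{C^{m'}}
\end{equation}
for all $g_1\in G$, $x'\in X$ and $\Theta$ supported in a fixed compact set.

Take $\omega$ relatively compact in $N\bar B$. By equivariance, the integral to be estimated equals $\int_{\bar B}\vartheta(b)S(b\cdot x)\,db$, where the derivatives of $\vartheta\in C_c^\infty(\bar B)$ are bounded by those of $\theta$. Put $\ell=R^\varepsilon$ and $a=\exp((\log\ell)\rho^\vee)$, and substitute $aba^{-1}$ for $b$. The operator $\Ad(a)$ is bounded on $\bar\fb$. So the function $b\mapsto\vartheta(aba^{-1})$ has bounded right invariant derivatives, uniformly in $\ell$. It is supported where $\|b\|\le C\ell^{C}$.

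We decompose this function by a partition of unity consisting of right translates of one function with small support. At the cost of a factor $\ell^C$, it suffices to estimate integrals $\int\vartheta_1(b)S(ab\cdot x')\,db$. Here $\vartheta_1$ is supported near $e$ and has bounded derivatives, and $x'=b_0a^{-1}\cdot x$ with $\|b_0\|\le C\ell^C$.

Fix $\kappa\in C_c^\infty(N)$, supported near $e$ and with integral $1$. Since $\mu(ana^{-1})=\ell\mu(n)$, the last integral equals
\begin{equation}\label{e:osc}
\int_G\Theta(g)\,e^{-i\ell\Lambda(g)}\,S(ag\cdot x')\,dg .
\end{equation}
Here $\Lambda(nb)=\mu(n)$, and $\Theta(nb)$ is $\kappa(n)\vartheta_1(b)$ times a fixed Jacobian.

If \eqref{e:osc} is non-zero, then some $x''=g\cdot x'$ with $g$ near $e$ satisfies $|\Delta(a\cdot x'')|\le2\ell$. Thus $|\Delta(x'')|\le C\ell^C$, whereas $\|x''\|\geq R/(C\ell^{C})$. If $\varepsilon$ is small and $R$ is large, Lemma \ref{l:proper} gives $\dist(f,\fq_{x''})>c$. If the supports were chosen small enough, it follows that $\dist(f,\fq_{x'})>c/2$. Hence there is a unit vector $\xi\in\fg_{x'}$ with $|\inp f\xi|$ bounded away from zero.

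Since $d\Lambda_e=\inp f\cdot$, the right derivative $R_\xi\Lambda$ is bounded away from zero on the support of $\Theta$. On the other hand, $R_\xi$ annihilates $g\mapsto S(ag\cdot x')$. We integrate by parts $M$ times with $R_\xi$ and apply \eqref{e:trivial}. This bounds \eqref{e:osc} by $C_MR^{C}\ell^{-M}\|\theta\|_{C^{M+m'}}$, where the exponent $C$ does not depend on $M$. Now take $M$ large.
\end{proof}

\begin{prop}\label{p:moderate}
For $h\in\cS(\A)$ and $F\in\cM(X)$, the series $\sum_jhF_j$ converges in $\cQ_\chi$. Its sum $[hF]$ is a continuous bilinear function on $\cS(\A)\times\cM_s(X)$, for every $s$.
\end{prop}

\begin{proof}
By the Hahn--Banach theorem it suffices to estimate $S(hF_j)$ uniformly over the $S\in\cD'_\chi$ with $|S|\le p_{-m,m}$, for each fixed $m$. Put $R=2^j$. Using a smooth cut-off, write $h=h_1+h_2$, with $h_1$ supported in $|\Delta|\le2R^\varepsilon$ and $h_2$ supported in $|\Delta|\geq R^\varepsilon$.

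As $h$ is a Schwartz function, $p_{-m,m}(h_2F_j)=O(R^{-A})$ for every $A$. The distribution $S_1=h_1S$ satisfies the hypothesis of Lemma \ref{l:decay}, up to a constant factor and with a larger $m$. Let $\theta\in C_c^\infty(\omega)$ have small support and integral $1$. By invariance of the measure on $X$,
$$
S_1(F_j)=\int_X\int_G\theta(g)F_j(g\cdot x)\,S_1(g\cdot x)\,dg\,dx .
$$
The function $g\mapsto\theta(g)F_j(g\cdot x)$ has $C^k$-norm $O(R^sp_{s,k}(F))$. It vanishes unless $R/4\le\|x\|\le4R$, and this region has polynomial volume. Hence $S_1(F_j)=O(R^{-A})$ for every $A$. All constants are bounded by a seminorm of $h$ times a seminorm of $F$.
\end{proof}

We record two consequences. First, the series $O_F:=\sum_jO_{F_j}$ converges in $C^\infty(Y)$ for every $F\in\cM(X)$, and
\begin{equation}\label{e:local}
hO_F=O([hF])\in\cK\qquad(h\in\cS(\A)).
\end{equation}
Second, let $S\in\cD'_\chi$ be such that $\Delta$ is bounded on its support. Then $S$ extends to a functional on $\cM(X)$ which is continuous on each $\cM_s(X)$, namely $S(F)=S([hF])$ with $h=1$ near $\Delta(\operatorname{supp}S)$. In both cases, identities that hold for compactly supported $F$ extend to $\cM(X)$ by continuity.

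\section{Distributions with singular support}\label{s:singular}

We use the transversal symbol of a distribution supported on a submanifold, see \cite{KV96}. If the transversal order is $k$, the symbol is a non-zero generalized section of the $k$-th symmetric power of the normal bundle, twisted by a density bundle. Tangential vector fields do not raise the order. An arbitrary vector field raises it by at most one, and multiplies the symbol by its normal component.

Let $T\in\cD'_\chi$. Since $B$ has finitely many orbits, every open set meeting $\operatorname{supp}T$ contains a relatively compact open set $U$ with the following property: $T|_U$ is non-zero and is supported on a single $B$-orbit $\cO$.

\begin{lemma}\label{l:symbol}
In this situation the transversal symbol of $T|_U$ is supported on relevant points.
\end{lemma}

\begin{proof}
This is Bruhat's argument. Write $\cO=B\cdot m$. The symbol is a generalized section of a homogeneous vector bundle, on whose fiber $V$ the algebra $\fn\cap\fg_m$ acts nilpotently. Its pull-back to $B$ is locally of the form $nt\mapsto\chi(n)s(t)$, with $s$ a $V$-valued distribution on $T_0$. For $\xi\in\fn\cap\fg_m$, equivariance on the right gives
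$$
d\chi(\Ad(t)\xi)\,s=-\xi\cdot s .
$$
Hence a power of the function $t\mapsto d\chi(\Ad(t)\xi)$ annihilates $s$. So $t\cdot m$ is relevant for every $t$ in the support of $s$.
\end{proof}

Let $\Omega\in\fZ$ be the Casimir element.

\begin{prop}\label{p:order}
Let $T\in\cD'_\chi$ vanish on $X^\circ$. If the distributions $\Omega^jT$, $j\geq0$, have bounded order, then $T=0$.
\end{prop}

\begin{proof}
Suppose that $T\ne0$, and choose $U$ and $\cO$ as above. Then $\cO\subset X\setminus X^\circ$. On $\cD'_\chi$ the element $\Omega$ acts as a non-zero multiple of $f$ plus an element of $U(\ft)$. The latter is tangential to $\cO$.

Suppose that $f$ is tangent to $\cO$ at a point $x$, that is, $f\in\fb+\fg_x$. Then $d\chi$ vanishes on $(\fb+\fg_x)^\perp=\fn\cap\fq_x$. If $x$ were also relevant, $d\chi$ would vanish on
$$
(\fn\cap\fg_x)\oplus(\fn\cap\fq_x)=\fn\cap\sigma_x\fn ,
$$
contrary to Lemma \ref{l:relevant} (a). By Lemma \ref{l:symbol}, the normal component of $f$ therefore has no zero on the support of the symbol. Hence $\Omega^j$ raises the transversal order of $T|_U$ by exactly $j$. This is a contradiction.
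\end{proof}

\begin{prop}\label{p:free}
The space $\cD'_{\chi,Z}$ of elements of $\cD'_\chi$ supported in $Z$ is a free $\cR$-module of finite rank.
\end{prop}

\begin{proof}
By Lemma \ref{l:symbol}, its elements are supported on the relevant points of $Z$. By Lemma \ref{l:relevant} (b), these form finitely many closed $N$-orbits. So it suffices to treat the distributions supported on one such orbit $\cO=N\cdot m$, with $m$ as in that lemma. Put $\sigma=\sigma_m$ and $\fq=\fq_m$.

Since $\sigma\rho^\vee=\rho^\vee$, the group $\exp\R\rho^\vee$ fixes $m$ and preserves $\cO$. We use it to grade the ring $D$ of algebraic differential operators on $\bX$. The function $\Lambda(n\cdot m)=\mu(n)$ on $\cO$ is given weight $1$, so that a root vector of height $k$ has weight $-k$. We extend $\Lambda$ to a polynomial of weight $1$ on $\bX$. Let $\delta_\cO$ be the invariant measure on $\cO$, and put
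$$
\cN=e^{i\Lambda}D\delta_\cO .
$$

Call a tempered distribution supported on $\cO$ \emph{finite} if its $N$-translates span a finite dimensional space on which $N$ acts by $\chi$ times unipotent operators. The elements of $\cN$ are finite. Conversely, the transversal symbol of a finite distribution is $e^{i\Lambda}$ times a polynomial section, so it is the symbol of an element of $\cN$. By induction on the transversal order, every finite distribution belongs to $\cN$. In particular this holds for the equivariant ones.

Following Kostant, we filter $\cN$ by declaring $e^{i\Lambda}P\delta_\cO$ to have degree at most the sum of the order and the weight of $P$. The associated graded space is the ring of polynomial functions on the conormal bundle of $\cO$. Its grading is non-negative, because the normal space at $m$ is $\bar\fb\cap\fq$. Translation by $d\Lambda$ identifies the conormal bundle with
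$$
\cC=\{(x,\eta)\mid x\in\cO,\ \eta\in\fq_x\cap(f+\fb)\}.
$$
An element $\xi\in\fg_\C$ of height $k$ raises the degree by at most $1-k$. On the graded space it acts by multiplication with $i\inp\xi\eta$. If $k\geq1$, then $\xi-d\chi(\xi)$ lowers the degree by at least $k$, and it acts on the graded space by the natural vector field on $\cC$. So the leading term of an equivariant element of $\cN$ is an $N$-invariant polynomial on $\cC$. Equivalently, it is an $N^\sigma$-invariant polynomial on $\fq\cap(f+\fb)$.

Complete $f$ and $2\rho^\vee$ to an $\mathfrak{sl}_2$-triple by an element $e$, and put $\Sigma=f+\fg^e$. By \cite{Kos78}, the action gives an isomorphism $N\times\Sigma\to f+\fb$, and restriction gives an isomorphism $\C[\fg]^\fg\to\C[\Sigma]$. Taking fixed points of $-\sigma$, we obtain
$$
N^\sigma\times(\Sigma\cap\fq)\simeq\fq\cap(f+\fb).
$$
Hence the leading terms of equivariant elements are exactly the restrictions of invariant polynomials on $\fg$. These are the leading terms of the elements $z(e^{i\Lambda}\delta_\cO)$ with $z\in\fZ$.

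By induction on the degree, the module under consideration is generated by $e^{i\Lambda}\delta_\cO$. By Lemma \ref{l:toda} (a) it is a quotient $\cR/J$. Its associated graded ring is $\C[\Sigma\cap\fq]$. By \cite{KR71}, the dimension of $\Sigma\cap\fq$ is the rank $r$ of the symmetric variety. Since $\cR$ is a domain of dimension $r$, we conclude that $J=0$.
\end{proof}

\section{Bessel functions}\label{s:bessel}

The group $G$, with the action of $G\times G$ by translations, is itself a Kloosterman space. The relevant maximal unipotent subgroup is $N\times\bar N$. Let $w_0\in G$ represent the longest Weyl element. The measure $\chi(n)\,dn$ on $Nw_0$ is equivariant for a regular character of $N\times\bar N$, and it is supported in $\{\Delta=0\}$. By Section \ref{s:moderate}, the functional
$$
\cI(\psi)=\int_N\psi(n)\chi(n)\,dn
$$
therefore extends from $C_c^\infty(G)$ to $\cM(G)$, continuously on each $\cM_s(G)$. The extension is equivariant under $N$ on both sides. It depends only on $\psi|_N$, and it is given by the integral if $\psi|_N$ has compact support.

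For $F\in\cM(X)$ and $\phi\in\cS(X)$ the function
$$
\psi_{F,\phi}(g)=\int_XF(g\cdot x)\phi(x)\,dx
$$
belongs to $\cM(G)$, because its left derivatives fall on $F$ and its right derivatives on $\phi$. We define $\cP F\in\cD'_{\bar\chi}$ by
$$
\cP F(\phi)=\cI(\psi_{F,\phi}).
$$
Formally, $\cP F(x)=\int_NF(n\cdot x)\chi(n)\,dn$.

\begin{lemma}\label{l:P}
{\rm(a)} The map $\cP$ commutes with $\fZ$, and $(\cP F)|_Y=O_F$.

{\rm(b)} For $F\in\cS(X)$, the distribution $\cP F$ depends only on $\varphi=O_F$. We denote it by $T_\varphi$. The form $(\varphi,\phi)\mapsto T_\varphi(\phi)$ is continuous on $\cK\times\cQ_{\bar\chi}$, and $T_{h\varphi}=hT_\varphi$ for $h\in\cS(\A)$.
\end{lemma}

\begin{proof}
The first assertion of (a) is clear. For the second we may assume that $F$ has compact support. If $\phi\in C_c^\infty(X^\circ)$, then $\psi_{F,\phi}|_N$ has compact support, and the assertion follows from Fubini's theorem.

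For $F\in\cS(X)$ we have $\psi_{F,\phi}\in\cM_0(G)$. By continuity of $\cI$ on that space, $|\cP F(\phi)|$ is bounded by a fixed seminorm of $F$ times a fixed seminorm of $\phi$. In particular the distributions $\Omega^j\cP F=\cP\Omega^jF$ have bounded order. If $O_F=0$, then $\cP F$ vanishes on $X^\circ$. Hence $\cP F=0$, by Proposition \ref{p:order} for $\bar\chi$. The last assertion holds because $\psi_{hF,\phi}$ and $\psi_{F,h\phi}$ agree on $N$.
\end{proof}

\begin{defi}
A \emph{Bessel function} of $X$ is a function $T|_Y$, where $T\in\cD'_{\bar\chi}$ is an eigendistribution of $\fZ$.
\end{defi}

By Lemma \ref{l:P} (a), if $F\in\cM(X)$ is an eigenfunction of $\fZ$, then $O_F$ is a Bessel function.

For a Casselman--Wallach representation $V$ of $G$, see \cite[Ch.~11]{Wal92}, let $\Wh(V)$ be the space of continuous functionals on $V$ that transform under $N$ like the elements of $\cD'_{\bar\chi}$. We will use the following two results.
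\begin{enumerate}
\item[(W1)] The functor $V\mapsto\Wh(V)$ is exact \cite[\S8]{CHM00}.
\item[(W2)] Let $V$ be smoothly induced from a finite dimensional representation $E$ of $\bar B$. Then an element of $\Wh(V)$ is determined by its restriction to the space $C_c^\infty(N,E)$ of sections supported in the open cell.
\end{enumerate}
For irreducible $E$, assertion (W2) is a consequence of Harish-Chandra's uniqueness theorem, see \cite[Cor.~8.3]{vdB23}. The general case follows by induction on the length of $E$.

\begin{prop}\label{p:onto}
Every eigendistribution $T\in\cD'_{\bar\chi}$ of $\fZ$ is of the form $\cP F$ with $F\in\cM(X)$. In particular, every Bessel function $J$ is smooth and satisfies $\cS(\A)J\subset\cK$.
\end{prop}

\begin{proof}
For a Casselman--Wallach representation $V$ with contragredient $\widetilde V$, define $\cP_V:\widetilde V\to\Wh(V)$ by
$$
(\cP_Vv)(w)=\cI\big(g\mapsto\inp{g^{-1}v}w\big).
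$$
This map is natural in $V$. We claim that it is onto. By the theorems of Casselman and Wallach, $V$ embeds as a closed subrepresentation in an induced representation as in (W2). By (W1) we may therefore assume that $V$ is itself induced.

For $v\in C_c^\infty(N,E^*)$ and $w\in C_c^\infty(N,E)$, the matrix coefficient has compact support on $N$, and
$$
(\cP_Vv)(w)=\Big\langle\int_Nv(n)\chi(n)\,dn,\int_Nw(n)\bar\chi(n)\,dn\Big\rangle .
$$
On $C_c^\infty(N,E)$, every element of $\Wh(V)$ has the form $w\mapsto\inp\eta{\int w\bar\chi}$ for some $\eta\in E^*$. The claim now follows from (W2).

Let $J_0\subset\fZ$ be the maximal ideal such that $T$ vanishes on $J_0\cS(X)$, and put $V=\cS(X)/\overline{J_0\cS(X)}$. This is a smooth Fr\'echet representation of moderate growth with an infinitesimal character. It is admissible, because on a symmetric space the $\fZ$-eigendistributions of a given $K$-type form a finite dimensional space \cite{vdB87}. So $V$ is a Casselman--Wallach representation, and $T\in\Wh(V)$.

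Write $T=\cP_Vv$. By the Dixmier--Malliavin theorem, the tempered distribution on $X$ defined by $v$ is a finite sum of convolutions of tempered distributions with elements of $C_c^\infty(G)$. Hence it is a function $F\in\cM(X)$, and $T=\cP F$. The last assertion follows from Lemma \ref{l:P} (a) and \eqref{e:local}.
\end{proof}

\section{The germ expansion}\label{s:germ}

Let $\fm$ be the ideal of the origin in the ring of complex polynomials on $\A$. It is generated by the $\Delta_\alpha$. We abbreviate $\cQ=\cQ_\chi$. The proof of the following result is deferred to Section \ref{s:appendix}.

\begin{prop}\label{p:finite}
The subspace $\fm\cQ$ has finite codimension in $\cQ$.
\end{prop}

It follows that each $\fm^k\cQ$ has finite codimension. It is also the image of a continuous map from a Fr\'echet space. Hence it is closed.

We fix a partition of unity $\beta_\nu(b)=\beta(2^\nu b)$, $\nu\in\mathbb Z$, on $\A\setminus\{0\}$, with $\beta\in C_c^\infty(\A\setminus\{0\})$. Let $\tilde\beta_\nu$ be the similar dilates of a function in $C_c^\infty(\A\setminus\{0\})$ that equals $1$ on the support of $\beta$. Put $\beta_{\geq\nu}=1-\sum_{\nu'<\nu}\beta_{\nu'}$. For every continuous seminorm on $\cQ$ there is a constant $d$ such that, for all $k$ and all $q\in\fm^k\cQ$,
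\begin{equation}\label{e:small}
\|\beta_\nu q\|+\|\tilde\beta_\nu q\|+\|\beta_{\geq\nu}q\|=O(2^{-\nu(k-d)})\qquad(\nu\to\infty).
\end{equation}
Indeed, on the supports of these functions a polynomial in $\fm^k$ is $O(2^{-\nu k})$, and each differentiation costs a factor $2^\nu$.

\begin{lemma}\label{l:flat}
Every $q\in\bigcap_k\fm^k\cQ$ is represented by a function in $\cS(X\setminus Z)$.
\end{lemma}

\begin{proof}
By \eqref{e:small} we have $q=(1-\beta_{\geq0})q+\sum_{\nu\geq0}\beta_\nu q$. The first term has a representative vanishing near $Z$. For every seminorm, the other terms decrease faster than any power of $2^{-\nu}$. By a diagonal choice they have representatives $\phi_\nu\in\cS(X)$ with the same property. The function $\tilde\beta_\nu\phi_\nu$ also represents $\beta_\nu q$, and it vanishes near $Z$. The series $\sum_\nu\tilde\beta_\nu\phi_\nu$ converges in $\cS(X)$, so its sum is flat on $Z$.
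\end{proof}

If $h\in\cS(\A\setminus\{0\})$, then $h\in\fm^k\cS(\A)$ for all $k$. So Lemma \ref{l:flat}, Proposition \ref{p:onto} and \eqref{e:local} give
\begin{equation}\label{e:besselflat}
\cS(\A\setminus\{0\})\,J\subset\cK^\flat\qquad\text{for every Bessel function $J$.}
\end{equation}

\begin{thm}[Germ expansion]\label{t:germ}
There exist finitely many Bessel functions $J_1,\dots,J_n$ of $X$ such that
$$
\cK=\sum_{k=1}^nC_c^\infty(\A)\,J_k+\sum_{\Phi\subsetneq\Pi\ \text{\rm stable}}\cK_\Phi .
$$
\end{thm}

\begin{proof}
By Proposition \ref{p:onto}, the right-hand side is contained in $\cK$ for any choice of the $J_k$. Fix $h_0\in C_c^\infty(\A)$ equal to $1$ near $0$. We first show that the classes $[h_0F]$, with $F\in\cM(X)$ an eigenfunction of $\fZ$, span $\cQ/\fm\cQ$.

Since $\fm\cQ$ is closed of finite codimension, a linear functional on the quotient is an element $S\in\cD'_\chi$ annihilated by $\fm$. Such an $S$ is supported in $Z$. Suppose that $S(F)=0$ for all eigenfunctions $F\in\cM(X)$. For $\theta\in C_c^\infty(\omega)$, the function
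$$
S_\theta(x)=\int_G\theta(g)S(g\cdot x)\,dg
$$
belongs to $\cS(X)$, by Lemma \ref{l:decay}. For an eigenfunction $F\in\cM(X)$ we have $\int_XS_\theta F\,dx=S(\theta*F)=0$, because $\theta*F$ is again an eigenfunction.

Now the direct integral decomposition of $L^2(X)$ is defined pointwise on $\cS(X)$, see \cite{Ber88}. So a non-zero Schwartz function pairs non-trivially with some generalized matrix coefficient of an irreducible unitary representation, formed with a smooth vector. Such a coefficient is an eigenfunction in $\cM(X)$. Hence $S_\theta=0$ for all $\theta$, and $S=0$.

We thus obtain eigenfunctions $F^{(1)},\dots,F^{(n)}$ such that the classes $b_k=[h_0F^{(k)}]$ span $\cQ$ modulo $\fm\cQ$. Let $q\in\cQ$. By iteration we find formal power series $P_1,\dots,P_n$ on $\A$ whose truncations below degree $l$ satisfy
$$
q-\sum_kP_k^{<l}\,b_k\in\fm^l\cQ\qquad\text{for all $l$.}
$$
By Borel's lemma there are $h_k\in C_c^\infty(\A)$ with Taylor series $P_k$. By Taylor's formula, $(h_k-P_k^{<l})b_k\in\fm^l\cQ$. Hence $q-\sum_kh_kb_k$ lies in $\fm^l\cQ$ for every $l$. We apply Lemma \ref{l:flat} and then the map $O$. In view of \eqref{e:flat}, the theorem follows with $J_k=O_{F^{(k)}}$.
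\end{proof}

\section{An extension theorem for Bessel functions}\label{s:hartogs}

\begin{thm}\label{t:hartogs}
Assume that $r\geq2$. Let $J\in C^\infty(Y)$ be an eigenfunction of $\cR$ such that $hJ\in\cK$ for all $h\in\cS(\A\setminus\{0\})$. Then $J$ is a Bessel function of $X$.
\end{thm}

\begin{proof}
By the closed graph theorem, the map $h\mapsto hJ$ is continuous from $\cS(\A\setminus\{0\})$ to $\cK$. So each seminorm of $\beta_\nu J$ is $O(2^{C|\nu|})$, for some $C$. For $q\in\cQ_{\bar\chi}$ consider the series
$$
\sum_{\nu\in\mathbb Z}T_{\beta_\nu J}(q)=\sum_{\nu\in\mathbb Z}T_{\beta_\nu J}(\tilde\beta_\nu q).
$$
By Lemma \ref{l:P} (b), its terms are bounded by $C2^{C|\nu|}\|\tilde\beta_\nu q\|$, for one fixed seminorm. As $\nu\to-\infty$, the norms $\|\tilde\beta_\nu q\|$ decrease faster than any power of $2^{\nu}$, since $q$ is represented by a Schwartz function. For $\nu\to\infty$ we use \eqref{e:small}. It follows that the series converges on $\fm^k\cQ_{\bar\chi}$ if $k$ is large.

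This subspace is closed. By the Banach--Steinhaus theorem the sum is a continuous functional on it. We extend the sum to a continuous functional $T$ on $\cQ_{\bar\chi}$, that is, to an element of $\cD'_{\bar\chi}$.

Let $\phi\in C_c^\infty(X\setminus Z)$. Then $\phi\in\fm^k\cS(X)$. Hence $T(\phi)=T_{hJ}(\phi)$ for every $h\in C_c^\infty(\A\setminus\{0\})$ that equals $1$ near $\Delta(\operatorname{supp}\phi)$. In particular $T|_Y=J$.

Choose $z_1,\dots,z_r\in\fZ$ such that the $\rad(z_j)$ generate $\cR$ and annihilate $J$. The function $\rad(z_j)(hJ)$ vanishes wherever $h$ is locally constant. By Lemma \ref{l:P}, the distribution $z_jT_{hJ}=T_{\rad(z_j)(hJ)}$ therefore vanishes near $\operatorname{supp}\phi$. We conclude that
$$
S_j:=z_jT\in\cD'_{\bar\chi,Z}\qquad(1\le j\le r).
$$

By Proposition \ref{p:free}, this space is a free module over the polynomial ring $\C[z_1,\dots,z_r]$. We now use that $r\geq2$. From $z_1S_2=z_2S_1$ it follows that $S_1=z_1S_0$ for some $S_0\in\cD'_{\bar\chi,Z}$. Then $z_1(S_j-z_jS_0)=0$, so that $S_j=z_jS_0$ for all $j$. Thus $T-S_0$ is an eigendistribution of $\fZ$, and its restriction to $Y$ is $J$.
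\end{proof}

\section{The case of rank one}\label{s:rankone}

We return to the notation of Section \ref{s:statement}. The computations in this section are of a familiar kind, compare \cite{AG13,BM05}. We include them because they determine the transfer factor.

\begin{lemma}\label{l:rankone}
Theorem \ref{t:main} holds if $r=1$.
\end{lemma}

\begin{proof}
The set $\Pi$ is a single orbit $\alpha$ of type (a), (b) or (c), and $\bL'=\SL_2$. Put $c=y_0^\alpha$ and $\kappa=|\Pi|$. We send $y_0g$ to $\diag(1,c)g$; in types (b) and (c) we use the first factor of $\bL_\C=\SL_2\times\SL_2$. This identifies $\bX'(\R)$ with the set of real matrices
$$
\begin{pmatrix}a&b\\ b'&d\end{pmatrix},\qquad ad-bb'=c .
$$
It identifies $X$ with the set of real symmetric, arbitrary real, or Hermitian matrices of determinant $c$, in types (a), (b) and (c) respectively. Moreover, $Y\simeq\R^\times$ through the coordinate $a$. In every case the phase of the Kloosterman integral is $\kappa(b+b')/a$.

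Each of these spaces is covered by the open sets $a\ne0$ and $b\ne0$. Schwartz functions on the first set give exactly $\cS(\R^\times)$. Let $F$ be a Schwartz function on the second set. We omit constant factors.

For arbitrary real matrices we use the coordinates $(a,b,d)$. The phase is $\kappa(b-c/b)/a+\kappa d/b$. Integrating over $d$ first, we find
$$
O_F(a)=\int_{\R^\times}\Psi(a,b)\,e^{i\kappa(b-c/b)/a}\,db,
$$
where $\Psi\in\cS(\R\times\R^\times)$ is arbitrary. If $c>0$, the phase has no critical point, and $O_F\in\cS(\R^\times)$.

For symmetric and Hermitian matrices with $c>0$, the entry $a$ never vanishes. So for $c>0$ all the spaces of Kloosterman integrals, including the genuine one, are $\cS(\R^\times)$, and there is nothing to prove.

Assume from now on that $c<0$. For symmetric and Hermitian matrices write $b=\sqrt{ad-c}\,e^{i\theta}$, with $\theta\in\{0,\pi\}$ in the symmetric case. The phase is
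$$
\frac{2\kappa\sqrt{-c}\cos\theta}a+\frac{2\kappa d\cos\theta}{|b|+\sqrt{-c}} .
$$
Integrating over $d$ we obtain, respectively,
$$
|a|^{1/2}\sum_{\theta=0,\pi}\Psi(a,\theta)\,e^{2i\kappa\sqrt{-c}\cos\theta/a}
\qquad\text{and}\qquad
\int_0^{2\pi}\Psi(a,\theta)\,e^{2i\kappa\sqrt{-c}\cos\theta/a}\,d\theta,
$$
where $\Psi$ is an arbitrary Schwartz function.

Put $s=\sgn a$. The two integrals have non-degenerate critical points, at $b=\pm\sqrt{-c}$ and at $\theta=0,\pi$. By the method of stationary phase, the space of Kloosterman integrals is
\begin{equation}\label{e:germs}
\cS(\R^\times)+\sum_\pm\varpi_\pm(s)\,|a|^{1/2}\,e^{\pm2i\kappa\sqrt{-c}/a}\,\cS(\R).
\end{equation}
Here
$$
\varpi_\pm(s)=\begin{cases}1&\text{for symmetric matrices,}\\ e^{\pm\pi is/4}&\text{for arbitrary real matrices,}\\ e^{\mp\pi is/4}&\text{for Hermitian matrices.}\end{cases}
$$
All elements of \eqref{e:germs} occur. Indeed, $\Psi$ may be concentrated near either critical point and multiplied by any Schwartz function of $a$. Note that \eqref{e:germs} does not change if $\varpi_+$ or $\varpi_-$ is multiplied by a non-zero constant.

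We regard genuine functions on $\widetilde Y$ as functions of $a$, by restricting them to the components of $\tilde y_0$ and $\tilde y_0h_\alpha$. These components lie above $a>0$ and $a<0$.

In types (b) and (c) the cover is trivial over $\SL_2(\R)$, and the two components lie in the same sheet. In type (b), $\gamma$ is constant and the two spaces coincide. In type (c), $\gamma$ is a multiple of $s$. The assertion then follows from $e^{\mp\pi is/4}=\mp is\,e^{\pm\pi is/4}$.

In type (a) the cover is obtained by lifting the angle $\phi$ of the vector $(a,b)$ to $\R/4\pi\mathbb Z$. The elements $\tilde y_0$ and $\tilde y_0h_\alpha$ correspond to $\phi=0$ and $\phi=\pi$. Above $b>0$, the sheet $0<\phi<\pi$ joins the open cells containing $\tilde y_0$ and $\tilde y_0h_\alpha$. Above $b<0$, the sheet $-\pi<\phi<0$ joins those containing $\tilde y_0$ and $-\tilde y_0h_\alpha$. So for genuine functions \eqref{e:germs} holds with
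$$
\varpi_+(s)=e^{\pi is/4},\qquad\varpi_-(s)=s\,e^{-\pi is/4}=-i\,e^{\pi is/4}.
$$
By \eqref{e:gamma}, $\gamma$ is a multiple of $e^{-\pi is/4}$. Hence $\gamma\,\cK(X')$ is the space for symmetric matrices.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

We argue by induction on $|\Pi|$. If $\Pi=\emptyset$ there is nothing to prove, and the case $r=1$ is Lemma \ref{l:rankone}. So we assume that $r\geq2$ and that the theorem holds whenever $\Pi$ is smaller. On $X'$ we consider genuine functions only.

\begin{lemma}\label{l:centre}
For every stable $\Phi\subsetneq\Pi$ we have $\cK_\Phi(X)=\gamma\,\cK_\Phi(X')$.
\end{lemma}

\begin{proof}
Let $\bL_\Phi$ be the derived group of $\bG_\Phi$. For $y\in Y$, let $X_y$ and $X'_y$ be the two spaces attached to $(\bG_\Phi,\tau,y)$ as in Section \ref{s:statement}. The cover restricts to an admissible cover, and $\gamma$ restricts to a transfer factor. Consider the closed subspace
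$$
\Gamma_y=\{(F,F')\mid O_F=\gamma\,O_{F'}\}\subset\cS(X_y)\times\cS(X_y').
$$
By the induction hypothesis, it projects onto both factors.

Let $C_\Phi$ be the identity component of the group of $z\in(\bT\cap\bL')(\R)$ with $z^\alpha=1$ for all $\alpha\in\Phi$. It lifts to the cover, by admissibility. It commutes with the unipotent groups of $\bG_\Phi$, and it preserves $\gamma$, being connected. Multiplication defines finite coverings of open and closed subsets,
$$
C_\Phi\times X_y\to X_\Phi,\qquad C_\Phi\times X'_y\to X'_\Phi .
$$
Both have the covering group $C_\Phi\cap\bL_\Phi$. Finitely many $y$ suffice to cover $X_\Phi$ and $X'_\Phi$.

The completed projective tensor product preserves surjections of Fr\'echet spaces. Hence $\cS(C_\Phi)\widehat\otimes\Gamma_y$ projects onto $\cS(C_\Phi\times X_y)$ and onto $\cS(C_\Phi\times X'_y)$. Summation over the fibers of the coverings is onto the Schwartz spaces of the images, and it preserves the relation $O_F=\gamma O_{F'}$. The lemma follows.
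\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{t:main}]
By Lemma \ref{l:centre} and \eqref{e:flat},
\begin{equation}\label{e:flatmatch}
\cK^\flat(X)=\gamma\,\cK^\flat(X').
\end{equation}
Let $J$ be a Bessel function of $X$. By Lemma \ref{l:toda} (b), and since $\gamma$ is locally constant, $\gamma^{-1}J$ is an eigenfunction of the Toda system of $X'$. By \eqref{e:besselflat} and \eqref{e:flatmatch}, we have $h\gamma^{-1}J\in\cK(X')$ for all $h\in\cS(\A\setminus\{0\})$. Theorem \ref{t:hartogs} now shows that $\gamma^{-1}J$ is a Bessel function of $X'$. By Proposition \ref{p:onto},
$$
C_c^\infty(\A)J\subset\gamma\,\cK(X').
$$
Together with \eqref{e:flatmatch} and Theorem \ref{t:germ}, this gives $\cK(X)\subset\gamma\,\cK(X')$. The opposite inclusion is proved in the same way, with the roles of $X$ and $X'$ interchanged.
\end{proof}

We finish with the spectral form of the transfer. For a character $\zeta$ of $\cR$, let $\mathcal E_\zeta(X)$ be the space of $T\in\cD'_\chi(X)$ such that
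$$
T(zF)=\zeta(\rad z)\,T(F)\qquad(z\in\fZ,\ F\in\cS(X)).
$$
Let $\mathcal E_\zeta(X')$ be the similar space of functionals on genuine functions. These spaces contain the relative Bessel distributions of $X$ and the Bessel distributions of $\widetilde G'$, for the representations with the corresponding infinitesimal characters.

\begin{cor}[Bessel identities]\label{c:bessel}
For every $\zeta$ there is a unique linear bijection $T\mapsto T'$ from $\mathcal E_\zeta(X)$ onto $\mathcal E_\zeta(X')$ such that
$$
T(F)=T'(F')\qquad\text{whenever}\qquad O_F=\gamma\,O_{F'} .
$$
\end{cor}

\begin{proof}
We first show that $T(F)$ depends only on $O_F$. Let $\bar\cP$ be the map of Section \ref{s:bessel} for the character $\bar\chi$. By Proposition \ref{p:onto}, we have $T=\bar\cP H$ for some $H\in\cM(X)$. The substitution $g\mapsto g^{-1}$ in $\cI$ gives $\bar\cP H_j(F)=\cP F(H_j)$ for the dyadic pieces $H_j$ of $H$. If $O_F=0$, then $\cP F=0$ by Lemma \ref{l:P} (b). Hence $T(F)=\sum_j\cP F(H_j)=0$.

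Thus $\mathcal E_\zeta(X)$ is the space of continuous $\zeta$-eigenfunctionals on the $\cR$-module $\cK(X)$. The same holds for $X'$. By Theorem \ref{t:main}, Lemma \ref{l:toda} (b) and the closed graph theorem, multiplication by $\gamma$ is an isomorphism of topological $\cR$-modules from $\cK(X')$ onto $\cK(X)$.
\end{proof}

\section{Appendix: a finiteness result}\label{s:appendix}

We prove Proposition \ref{p:finite}, using elementary facts on algebraic $D$-modules for which we refer to \cite[Ch.~1]{HTT08}. A related use of $D$-modules with a Whittaker condition is found in \cite{Li26}. Let $X$ be a Kloosterman space, and let $D$ be the ring of algebraic differential operators on the affine variety $\bX_\C$. Consider the coherent right $D$-module
$$
\cN=D/(\fn_\chi D+\fm D).
$$
We have $\cN\otimes_D\cS(X)=\cS(X)/(\fn_\chi\cS(X)+\fm\cS(X))$, and this space maps onto $\cQ/\fm\cQ$. So it suffices to show that it is finite dimensional.

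The group $\bN$ acts algebraically on $\cN$ by conjugation. For $\xi\in\fn_\C$, right multiplication by $\xi+d\chi(\xi)$ agrees on $\cN$ with $-\operatorname{ad}\xi$, so it is locally nilpotent. The support of $\cN$ is a closed $\bN$-stable subset of $\bZ$.

Take an irreducible component of the support. Let $C$ be a smooth $\bN$-stable dense open subset of it that meets no other component. By Kashiwara's equivalence, near $C$ the module $\cN$ is the direct image of a coherent equivariant module $\cN_C$ on $C$ with full support. By generic freeness, the fiber $\cN_C/\cN_C\fm_x$ is non-zero at a general point $x\in C$, where $\fm_x$ is the maximal ideal of $x$.

Let $\xi\in\fn_\C\cap\fg_{x,\C}$. The corresponding vector field on $C$ vanishes at $x$ and has nilpotent linear part there. Its divergence at $x$ is therefore zero, and so it acts by zero on the fiber. On the other hand, $\xi+d\chi(\xi)$ acts locally nilpotently. Hence $d\chi(\xi)=0$, and $x$ is relevant. By Lemma \ref{l:relevant} (b), the support of $\cN$ is a finite union of closed $\bN$-orbits.

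Let $\mathbf O=\bN\cdot m$ be one of these orbits. It is an affine space, and the stabilizer of $m$ is connected. A coherent equivariant module on it is therefore a finite direct sum of copies of the rank one module $\mathcal L$ defined by the function $e^{i\Lambda}$, where $\Lambda(n\cdot m)=\mu(n)$. By Kashiwara's equivalence, $\cN$ is a finite direct sum of direct images of such modules. If $I$ is the ideal of $\mathbf O$, each summand contributes
$$
\mathcal L\otimes_{D_{\mathbf O}}\big(\cS(X)/I\cS(X)\big)
$$
to $\cN\otimes_D\cS(X)$.

Suppose that $\mathbf O$ has no real point. Then the sum of the squared absolute values of a set of generators of $I$ is a polynomial without zeros on $X$. It is an invertible multiplier of $\cS(X)$, so the contribution is zero.

Otherwise $\mathbf O$ is defined over $\R$ and is smooth. Then $\cS(X)/I\cS(X)$ is the Schwartz space of the preimage of $\mathbf O(\R)$ in $X$, which is a finite union of real affine spaces. On each of them, multiplication by $e^{i\Lambda}$ identifies the contribution with the quotient of the Schwartz space by the span of the partial derivatives. This quotient has dimension one. The proof of Proposition \ref{p:finite} is complete.

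\end{document}
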